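\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fzn}{F(2^{\Z^n})}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{On periodic triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the local problems that have continuous solutions on the free part $F(2^{\mathbb{Z}^n})$ of the shift, in every dimension $n$, and more generally for finitely generated torsion-free nilpotent groups. The periodic solutions of a local problem are the vertices of a simplicial complex whose edges are local moves. We show that a continuous solution exists if and only if this complex contains a triangle whose corners have pairwise coprime periods, and whose sides and interior have the corresponding products as periods. The reason is that every free action, whatever its dimension, is covered by three overlapping clopen sets, each carrying an exactly periodic structure. We then find all sets of cubes that admit a clopen tiling of $F(2^{\mathbb{Z}^n})$; cubes of sides $2$, $3$ and $5$ suffice for every $n$. We also show that finite quotients determine continuous chromatic numbers up to a factor of $3$, and we solve the continuous graph homomorphism problem in all dimensions, apart from one critical value of a numerical invariant of the target graph.
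\end{abstract}

\maketitle

\section{Introduction}

Continuous combinatorics asks which local problems on the orbits of a free group action can be solved by a continuous labeling. A local problem on a group $\Gamma$ is a subshift of finite type $Y\subseteq A^\Gamma$, and the question is whether there is a continuous equivariant map to $Y$ from the free part $F(2^\Gamma)$ of the Bernoulli shift. The subject grew out of Borel combinatorics \cite{KST} and the marker constructions of Gao and Jackson \cite{GJ15}. By work of Bernshteyn and Seward (see \cite{Be}), it is also the study of the problems that a deterministic distributed algorithm can solve in $O(\log^* N)$ rounds.

For $\Gamma=\Z^2$ the basic result is the Twelve Tiles Theorem of Gao, Jackson, Krohne and Seward \cite{GJKS}, which expresses continuous solvability through periodic patterns with two coprime periods and the transitions between them. They note that a version for all dimensions is hard even to formulate, and prove only a weak one. Bernshteyn \cite{Be} gives a family of finite test graphs for every countable group, but these do not relate the problem to its periodic solutions.

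Recent work shows that the dimension matters. Gao and Jackson \cite{GJ26} proved that $\fzn$ has a clopen nondegenerate partition into rectangles with at most $n+1$ meeting at a point when $n=2$, but not even a Borel one when $n\geq 3$; their general construction allows exponentially many to meet. Wang \cite{Wa} proved that the class of graphs receiving a continuous homomorphism from $\fzn$ shrinks strictly with $n$. There is a natural reason to expect ever more conditions as $n$ grows. Marker constructions cut the orbits into bounded regions, and by Lebesgue's covering theorem some $n+1$ of these must meet, so that $n+1$ partial solutions have to be reconciled at once.

We show that three are enough, if bounded regions are replaced by periodic ones. Let $\Gamma_m$ be the subgroup of $\Gamma$ generated by all $m$-th powers, so that $\Gamma_m=m\Z^n$ when $\Gamma=\Z^n$. A point of $Y$ has {\em period $m$} if $\Gamma_m$ fixes it. Two periodic points differ by a {\em local move} if the set where they disagree breaks into finite pieces that are too far apart for the constraints of $Y$ to link them. More generally, a finite set of periodic points with this property is declared to be a simplex. This defines a simplicial complex $\sK(Y)$, in which the points of period $m$ span a finite subcomplex $\sK_m(Y)$. For $\Z^n$, the vertices of $\sK_m(Y)$ are the solutions on the torus $(\Z/m\Z)^n$. A {\em periodic triangle of type $(m_1,m_2,m_3)$} consists of
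\begin{itemize}
\item three points $y_i\in\sK_{m_i}(Y)$,
\item three paths, joining $y_i$ to $y_j$ in $\sK_{m_im_j}(Y)$, and
\item one disk in $\sK_{m_1m_2m_3}(Y)$ bounded by these paths.
\end{itemize}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Gamma$ be an infinite, finitely generated, torsion-free nilpotent group, and let $Y\subseteq A^\Gamma$ be a subshift of finite type. The following are equivalent:
\begin{enumerate}
\item there is a continuous equivariant map from $F(2^\Gamma)$ to $Y$;
\item $Y$ has a periodic triangle of type $(m_1,m_2,m_3)$ for some pairwise coprime $m_1,m_2,m_3$;
\item $Y$ has a periodic triangle of type $(m_1,m_2,m_3)$ for all sufficiently large pairwise coprime $m_1,m_2,m_3$.
\end{enumerate}
\end{thm}

The criterion has the same form in every dimension, and involves only paths and one null-homotopy. In particular, when $\sK(Y)$ is simply connected, the only obstructions are arithmetic and can be tested one prime at a time (Corollary~\ref{cor:primes}). Of course the criterion is not an algorithm, since the problem is undecidable already for $\Z^2$ \cite{GJKS}.

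The geometric content of Theorem~\ref{thm:main} is a new marker theorem. Here $B_R$ is the ball of radius $R$ in $\Gamma$.

\begin{thm}\label{thm:patch}
Let $\Gamma$ be as above, acting freely and continuously on a $0$-dimensional Polish space $X$. Let $m_1,m_2,m_3$ be pairwise coprime and let $R\geq1$. There are a clopen partition $X=X_1\cup X_2\cup X_3$ and continuous maps $\theta_i\colon B_R\cdot X_i\to\Gamma/\Gamma_{m_i}$ such that $\theta_i(g\cdot x)=g\,\theta_i(x)$ whenever $g\in B_R$ and both $x$ and $g\cdot x$ lie in $B_R\cdot X_i$.
\end{thm}

The number three cannot be lowered in either theorem; see Section~\ref{sec:more}.

We give three applications. First, for every Cayley graph of $\Gamma$, the chromatic numbers of the finite quotients $\Gamma/\Gamma_m$ determine the continuous chromatic number up to a factor of $3$ (Corollary~\ref{cor:chrom}).

The second concerns the tiling problem of \cite{GJKS}, which asks when a finite set of boxes admits a clopen tiling. Chandgotia and Thorat \cite{CT} solved it for $n=2$. For general $n$, the basic tiling of \cite{GJ15} uses $2^n$ different boxes.

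\begin{thm}\label{thm:boxes}
Let $\sT$ be a finite set of boxes in $\Z^n$, and suppose that
\begin{itemize}
\item[$(*)$] for all primes $\ell,\ell'$, possibly equal, and all $j\leq n$, some box in $\sT$ has volume prime to $\ell$ and $j$-th side prime to $\ell'$.
\end{itemize}
Then $\fzn$ has a clopen tiling by $\sT$. If $n\geq2$ and $\sT$ consists of cubes, then $(*)$ is also necessary.
\end{thm}

Thus any three boxes of pairwise coprime volumes tile $\fzn$. It follows that in every dimension the cubes of sides $2$, $3$ and $5$ tile all large tori $(\Z/m\Z)^n$, although $n+1$ sizes of nontrivial cubes are needed to tile all large boxes.

The third application is to the graph homomorphism problem of \cite{GJKS}. The {\em reduced homotopy group} $\pi_1^*(H)$ of a finite connected graph $H$ is its fundamental group modulo all closed walks of length $4$. An element is {\em odd} if it is represented by walks of odd length. Let $\|\gamma\|$ be the least length of a walk representing $\gamma$, and let $\tau(\gamma)=\lim_k\|\gamma^k\|/k$.

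\begin{thm}\label{thm:hom}
Let $H$ be a finite connected graph.
\begin{enumerate}
\item If $\tau(\gamma)<1$ for some odd $\gamma\in\pi_1^*(H)$, then for every $n$ there is a continuous homomorphism from the standard Schreier graph on $\fzn$ to $H$.
\item If $\tau(\gamma)>1$ for every odd $\gamma\in\pi_1^*(H)$, then there is no such homomorphism for any $n\geq2$.
\end{enumerate}
\end{thm}

Part (1) was known when $\gamma^2=1$, by \cite{GJKS} for $n=2$ and by Wang \cite{Wa} for all $n$. Wang's proof also uses short representatives of high powers. By the theorem, the dependence on $n\geq 2$ found in \cite{Wa} occurs only when the least value of $\tau$ on odd elements is exactly $1$.

The proof of Theorem~\ref{thm:main} uses the failure of the Borsuk--Ulam theorem for groups whose order is not a prime power. This phenomenon goes back to Conner and Floyd \cite{CF}. The use of Sylow subgroups to kill equivariant obstructions is familiar from \"Ozaydin's work \cite{Oz} on the Tverberg problem; see also \cite{BG}. We prove the form we need, Theorem~\ref{thm:top}, but claim no originality for the method. The passage from topology to clopen sets uses partitions of unity as in the theory of asymptotic dimension \cite{CJMST}. The complex $\sK(Y)$ is a relative of the Hom complexes of graph theory \cite{BK} and of the homotopies between block maps in \cite{PS}.

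Section~\ref{sec:complex} fixes notation and defines $\sK(Y)$. Section~\ref{sec:top} contains the topological argument, which is applied to free actions in Section~\ref{sec:patch}, where Theorem~\ref{thm:patch} is proved. Theorem~\ref{thm:main} and its first corollaries are in Section~\ref{sec:main}. Sections~\ref{sec:boxes} and \ref{sec:hom} treat tilings and graph homomorphisms. Section~\ref{sec:more} discusses sharpness, gives a second proof of the key topological fact, and lists two questions.

\section{The Complex of Periodic Points}\label{sec:complex}

From now on $\Gamma$ is an infinite, finitely generated, torsion-free nilpotent group with a fixed finite symmetric generating set. We write $|g|$ for word length, $B_R=\{g\colon |g|\leq R\}$, and $\rho(h,h')=|h'h^{-1}|$. The shift action on $A^\Gamma$ is $(g\cdot y)(h)=y(hg)$. A {\em free $\Gamma$-space} is a $0$-dimensional Polish space $X$ with a free continuous action of $\Gamma$. On $X$ we set $\rho(x,g\cdot x)=|g|$, and $\rho=\infty$ between different orbits.

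A subshift of finite type $Y\subseteq A^\Gamma$, with $A$ finite, has a {\em range} $r\geq1$: every $y\in A^\Gamma$ that agrees on each ball of radius $r$ with some element of $Y$ belongs to $Y$. We fix a range along with $Y$. A continuous equivariant map $X\to Y$ is the same thing as a continuous $f\colon X\to A$ such that $h\mapsto f(h\cdot x)$ belongs to $Y$ for all $x$. We call $Y$ {\em continuously solvable} if such a map exists for $X=F(2^\Gamma)$.

\begin{thm}[Bernshteyn, Seward; {\cite[Theorem 1.12]{Be}}]\label{thm:univ}
If $Y$ is continuously solvable, then every free $\Gamma$-space admits a continuous equivariant map to $Y$.
\end{thm}

Put $G_m=\Gamma/\Gamma_m$. The next two lemmas are standard.

\begin{lem}\label{lem:nil}
\begin{enumerate}
\item[(i)] $G_m$ is finite, and every prime dividing its order divides $m$. If $m,m'$ are coprime, then $\Gamma_{mm'}=\Gamma_m\cap\Gamma_{m'}$ and $G_{mm'}=G_m\times G_{m'}$.
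\item[(ii)] For every $R$ we have $\Gamma_m\cap B_R=\{1\}$ for all large $m$.
\item[(iii)] There is an integer $d$ with $|B_{12L}|\leq d\,|B_L|$ for all $L\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
A finitely generated nilpotent group of finite exponent is finite, and is the product of its Sylow subgroups. This gives (i). For (ii), embed $\Gamma$ in the group of unitriangular $k\times k$ integer matrices \cite[Chapter 5]{Se}. By the binomial formula, every $m$-th power is congruent to the identity modulo $m/\gcd(m,k!)$, and hence so is every element of $\Gamma_m$. Part (iii) holds because $|B_L|$ lies between two constant multiples of a fixed power of $L$ \cite{Ba}.
\end{proof}

\begin{lem}\label{lem:greedy}
Let $S$ be a clopen subset of a free $\Gamma$-space, and suppose that each point of $S$ has at most $d$ points of $S$ within distance $L$, counting itself. There is a continuous $\kappa\colon S\to\{1,\dots,d\}$ that takes different values at distinct points within distance $L$, such that every point of $S$ is within distance $L$ of $\kappa^{-1}(1)$.
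\end{lem}

\begin{proof}
Partition $S$ into clopen sets $S_0,S_1,\dots$, none of which contains two distinct points within distance $L$. Color these sets in order, giving each point the least color not yet used within distance $L$ of it.
\end{proof}

\begin{defn}
Let $Y$ have range $r$. The {\em clusters} of a set $D$, in $\Gamma$ or in a free $\Gamma$-space, are the classes of the equivalence relation on $D$ generated by $\rho\leq 2r$. For $\sigma\subseteq Y$ let
$$D(\sigma)=\{h\in\Gamma\colon y(h)\neq y'(h)\mbox{ for some }y,y'\in\sigma\}.$$
The vertices of $\sK(Y)$ are the periodic points of $Y$. A finite nonempty set $\sigma$ of vertices is a simplex if all clusters of $D(\sigma)$ are finite. The full subcomplex on the points of period $m$ is $\sK_m(Y)$.
\end{defn}

The complex $\sK_m(Y)$ is finite, and the shift acts on it through $G_m$. For a simplex $\sigma$ of $\sK_m(Y)$, the set $D(\sigma)$ is invariant under right multiplication by $\Gamma_m$, so its clusters have bounded diameter. We use the same symbol for a complex and its geometric realization, whose points are probability vectors on the vertex set.

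\begin{defn}
Let $\Delta$ be the triangle of probability vectors $\lambda=(\lambda_1,\lambda_2,\lambda_3)$. For nonempty $I\subseteq\{1,2,3\}$, let $\Delta_I$ be the face of vectors supported in $I$, and let $m_I=\prod_{i\in I}m_i$. A {\em periodic triangle of type $(m_1,m_2,m_3)$} is a simplicial map from some triangulation of $\Delta$ to $\sK(Y)$ that sends each $\Delta_I$ into $\sK_{m_I}(Y)$.
\end{defn}

\section{Equivariant Maps for Finite Nilpotent Groups}\label{sec:top}

In this section $G$ is a finite nilpotent group. For each Sylow subgroup $P$ we have $G=P\times P'$, where $P'$ is the product of the other Sylow subgroups.

\begin{defn}
A $G$-space $Z$ is {\em admissible} if it is simply connected and, for every Sylow subgroup $P$, some path component of the fixed set $Z^P$ is invariant under $G$.
\end{defn}

\begin{example}\label{ex:join}
Let $m_1,m_2,m_3$ be pairwise coprime and let $G=G_{m_1}\times G_{m_2}\times G_{m_3}$. The join $J=G_{m_1}*G_{m_2}*G_{m_3}$ has as its simplices the sets with at most one vertex from each factor. It is simply connected, being the join of a connected graph and a nonempty set. A nontrivial Sylow subgroup lies in one factor, and its fixed set is the join of the other two, which is connected. So $J$ is admissible.
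\end{example}

\begin{thm}\label{thm:top}
If $Z$ is an admissible $G$-space, then every finite free $G$-CW complex, of any dimension, admits a continuous equivariant map to $Z$.
\end{thm}

\begin{proof}
We may assume that $G$ is nontrivial. Let $E$ be a contractible free $G$-CW complex, with skeleta $E^k$. Every finite free $G$-CW complex maps equivariantly to some $E^k$, so it suffices to treat these. For each Sylow subgroup $P$, fix a point $c_P$ in an invariant path component of $Z^P$. Call a $G$-map $E^k\to Z$ {\em good} if, for every $P$, it is $P$-equivariantly homotopic to the constant map $c_P$. Since $Z$ is simply connected and the action on $E$ is free, there is a $G$-map $E^1\to Z$, and it is good. We show that a good map on $E^k$, $k\geq1$, yields a good map on $E^{k+1}$.

As $Z$ is simply connected, $\pi=\pi_{k+1}(Z)$ needs no base point and is a $G$-module. For $H\leq G$, let $C^*(H)=\Hom_H(C_*(E),\pi)$, whose cohomology is $H^*(H;\pi)$. Let $[E^{k+1},Z]_H$ be the set of $H$-homotopy classes of $H$-maps. We use two facts of elementary obstruction theory \cite[Section II.3]{tD}.
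\begin{enumerate}
\item[(a)] An $H$-map $t\colon E^{k+1}\to Z$ has an obstruction cocycle $o(t)\in C^{k+2}(H)$, recording the restrictions of $t$ to the attaching spheres of the $(k+2)$-cells. It depends only on the homotopy class of $t$, and vanishes for constant maps.
\item[(b)] Given $z\in C^{k+1}(H)$, one obtains an $H$-map $z+t$ by adding the sphere $z(e)$ to $t$ inside each $(k+1)$-cell $e$. It agrees with $t$ on $E^k$, and $o(z+t)=o(t)+\delta z$. This defines an action of $C^{k+1}(H)$ on $[E^{k+1},Z]_H$. Coboundaries act trivially, and two classes lie in the same orbit if and only if their restrictions to $E^k$ are $H$-homotopic.
\end{enumerate}

A good map on $E^k$ is null-homotopic, so it extends to a $G$-map $t\colon E^{k+1}\to Z$. By (b), for each $P$ there is $z_P\in C^{k+1}(P)$ with
\begin{equation}\label{eq:zp}
[t]=z_P+[c_P]\quad\mbox{in }[E^{k+1},Z]_P.
\end{equation}
Then $o(t)=\delta z_P$. So the class of $o(t)$ in $H^{k+2}(G;\pi)$ restricts to zero on every Sylow subgroup, and is therefore zero \cite[Section III.10]{Br}. After changing $t$ by a cochain in $C^{k+1}(G)$, and choosing the $z_P$ again, we may assume $o(t)=0$. Now every $z_P$ is a cocycle.

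Let $S_P\leq C^{k+1}(P)$ be the stabilizer of $[c_P]$. It contains the coboundaries. Since $|P|$ annihilates $H^{k+1}(P;\pi)$, it follows that
\begin{equation}\label{eq:kill}
|P|\,z\in S_P\quad\mbox{for every cocycle }z\in C^{k+1}(P).
\end{equation}
Because $P$ is normal, $G$ acts by conjugation on $C^{k+1}(P)$ and on $[E^{k+1},Z]_P$, compatibly with (b). It fixes $[t]$ because $t$ is a $G$-map. It fixes $[c_P]$ because $c_P$ and $g\cdot c_P$ are joined by a path in $Z^P$. By \eqref{eq:zp}, we get $gz_P-z_P\in S_P$ for all $g\in G$. Hence
$$u_P=\sum_{g\in P'}gz_P$$
is a cocycle in $C^{k+1}(G)$ with $u_P\equiv|P'|\,z_P$ modulo $S_P$.

Choose integers $a_P$, divisible by $|P'|$, with $a_P|P'|\equiv1\pmod{|P|}$, and let $u=\sum_Pa_Pu_P$. By \eqref{eq:kill}, $a_Pu_P\equiv z_P$ modulo $S_P$. For any other Sylow subgroup $Q$, the integer $a_Q$ is divisible by $|P|$, so $a_Qu_Q\in S_P$. Thus $u\equiv z_P$ modulo $S_P$ for every $P$, and the $G$-map $(-u)+t$ is good.
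\end{proof}

\section{Periodic Patches in Free Actions}\label{sec:patch}

\begin{defn}\label{def:real}
Let $K$ be a finite simplicial complex with vertex set $V$, on which $\Gamma$ acts by automorphisms. We call $K$ {\em realizable} if for every free $\Gamma$-space $X$ and every $R$ there is a continuous $\varphi\colon X\to V$ such that
$$\sigma_x=\{g^{-1}\cdot\varphi(g\cdot x)\colon g\in B_R\}$$
is a simplex of $K$ for every $x\in X$.
\end{defn}

\begin{thm}\label{thm:real}
Suppose that $\Gamma$ acts on $K$ through $G=G_M$, and that some admissible $G$-space has a continuous equivariant map to $K$. Then $K$ is realizable.
\end{thm}

\begin{proof}
Let $d$ be as in Lemma~\ref{lem:nil}(iii), and let $E$ be the join of $d$ copies of $G$. Its points are the probability vectors on $\{1,\dots,d\}\times G$ whose support meets each $\{j\}\times G$ at most once. This is a finite free $G$-complex, so Theorem~\ref{thm:top} gives a continuous equivariant $\Psi\colon E\to K$.

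Fix $X$ and $R$, and let $L\geq R$ be a large even integer. By Lemma~\ref{lem:greedy} there is a clopen $S\subseteq X$ whose points are more than $L$ apart, such that every point of $X$ is within $L$ of $S$. The balls of radius $L/2$ about points of $S$ are disjoint, so each point of $S$ has at most $|B_{6L}|/|B_{L/2}|\leq d$ points of $S$ within distance $5L$. Choose a continuous $\kappa\colon S\to\{1,\dots,d\}$ such that distinct points of the same color are more than $5L$ apart. Writing $\bar h$ for the image of $h$ in $G$, define
$$w(x)=\sum_{s\in S,\ x=h\cdot s}\max\{0,\,2-|h|/L\}\,\delta_{(\kappa(s),\bar h)}.$$
The function $w$ is continuous and takes finitely many values, and $\|w(x)\|_1\geq1$. For $g\in B_R$, at most one $s$ of each color contributes to $w(x)$ or $w(g\cdot x)$. Hence $\nu(x)=w(x)/\|w(x)\|_1$ lies in $E$, and
$$\|w(g\cdot x)-g\cdot w(x)\|_1\leq dR/L,\qquad \|\nu(g\cdot x)-g\cdot\nu(x)\|_1\leq 2dR/L.$$

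Let $\mu=\Psi\circ\nu$. Neither $E$ nor $\Psi$ depends on $L$. So by uniform continuity we can take $L$ so large that
$$\|\mu(g\cdot x)-g\cdot\mu(x)\|_\infty<1/|V|\quad\mbox{for all }x\in X,\ g\in B_R.$$
Let $\varphi(x)$ be the first vertex, in a fixed order, of maximal weight in $\mu(x)$. The weight of $\varphi(g\cdot x)$ in $\mu(g\cdot x)$ is at least $1/|V|$, so its weight in $g\cdot\mu(x)$ is positive. Thus $\sigma_x$ is contained in the support of $\mu(x)$, which is a simplex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patch}]
The join $J$ of Example~\ref{ex:join} is realizable. Take $\varphi$ for the radius $2R$, and let $X_i=\varphi^{-1}(G_{m_i})$. For $x\in B_R\cdot X_i$, the simplex $\sigma_x$ has exactly one vertex in $G_{m_i}$, which we call $\theta_i(x)$. Choose $h\in B_R$ with $h\cdot x\in X_i$, so that $\theta_i(x)=h^{-1}\varphi(h\cdot x)$. If $g\in B_R$, then $hg^{-1}\in B_{2R}$, and so $\sigma_{g\cdot x}$ contains $gh^{-1}\varphi(h\cdot x)=g\,\theta_i(x)$.
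\end{proof}

\section{Periodic Triangles and Continuous Solutions}\label{sec:main}

We first turn realizations into solutions.

\begin{lem}\label{lem:glue}
If $\sK_M(Y)$ is realizable for some $M$, then $Y$ is continuously solvable.
\end{lem}

\begin{proof}
Let $b\geq1$ bound the diameters of the clusters of $D(\sigma)$ for all simplices $\sigma$ of $\sK_M(Y)$, and let $R_0=b+2r$. Given a free $\Gamma$-space $X$, take $\varphi$ as in Definition~\ref{def:real} with $R=2R_0$. Each $x'\in X$ proposes a labeling $v_{x'}$ of its orbit, namely $v_{x'}(h\cdot x')=\varphi(x')(h)$. If we identify the orbit of $x$ with $\Gamma$ by $h\mapsto h\cdot x$, then $v_{g\cdot x}$ becomes $g^{-1}\cdot\varphi(g\cdot x)\in Y$. So the proposals of the points within distance $R$ of $x$ form the simplex $\sigma_x$.

Let $D$ be the clopen set of those $x$ for which the values $v_{x'}(x)$, $\rho(x,x')\leq R_0$, are not all equal. We claim that the clusters of $D$ have diameter at most $b$. Fix $x\in D$. If $|h|\leq R_0$ and $h\cdot x\in D$, then $h\in D(\sigma_x)$; in particular $1\in D(\sigma_x)$. Consider a chain $x,h_1\cdot x,h_2\cdot x,\dots$ in $D$ with steps at most $2r$. If $h_i$ lies in the cluster of $1$ in $D(\sigma_x)$, then $|h_{i+1}|\leq b+2r=R_0$, and so $h_{i+1}$ lies in that cluster too. The claim follows by induction.

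Color $X$ continuously so that distinct points within distance $b$ get different colors, and call the point of least color in each cluster of $D$ its {\em root}. Put $f(x)=v_x(x)$ for $x\notin D$. For $x\in D$, put $f(x)=v_{x'}(x)$, where $x'$ is the root of the cluster of $x$. Then $f$ is continuous.

A ball $W$ of radius $r$ meets at most one cluster of $D$. Let $x'$ be the root of that cluster, or the center of $W$ if there is none. Every point of $W$ is within $R_0$ of $x'$, so $f$ agrees with $v_{x'}$ both on $W\cap D$ and on $W\setminus D$. Since $Y$ has range $r$, the labeling $f$ is a solution.
\end{proof}

For the converse we need a local rule, as in \cite{Be}. A labeling of $\Gamma$ is {\em $t$-proper} if distinct points within distance $t$ have different labels.

\begin{lem}\label{lem:rule}
If $Y$ is continuously solvable, then there is $t\geq 1$ such that, for every finite set $C$, the space of $t$-proper labelings $\Gamma\to C$ has a continuous equivariant map to $Y$.
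\end{lem}

\begin{proof}
Let $Z_j$ be the space of $j$-proper labelings $\Gamma\to\{1,\dots,|B_j|\}$, which is nonempty by greedy coloring. The product $\prod_{j\geq1}Z_j$ is a compact free $\Gamma$-space, so by Theorem~\ref{thm:univ} it has a continuous equivariant map to $Y$. By compactness and equivariance, this map factors through $Z_1\times\dots\times Z_t$ for some $t$. From a $t$-proper labeling by $C$ we obtain an element of $Z_j$, for each $j\leq t$, by running the greedy coloring on the label classes in a fixed order. This operation is continuous and equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (3) implies (2). Assume (2), and let $M=m_1m_2m_3$. Identify $\Delta$ with the triangle of $J=G_{m_1}*G_{m_2}*G_{m_3}$ spanned by the three identity elements. Every $G_M$-orbit in $J$ meets $\Delta$ exactly once, and the stabilizer of a point with support $I$ is the image of $\Gamma_{m_I}$. This subgroup fixes $\sK_{m_I}(Y)$ pointwise. So the periodic triangle extends to an equivariant map
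\begin{equation}\label{eq:J}
J\longrightarrow\sK_M(Y),
\end{equation}
which is simplicial for an invariant triangulation of $J$. Now (1) follows from Example~\ref{ex:join}, Theorem~\ref{thm:real} and Lemma~\ref{lem:glue}.

Assume (1). Take $t$ from Lemma~\ref{lem:rule}, put $N=|B_t|$, and let $\Phi$ be a continuous equivariant map to $Y$ from the $t$-proper labelings by $\{1,2,3\}\times\{1,\dots,N\}$. By compactness there is $s$ such that $\Phi(z)(h)$ depends only on the restriction of $z$ to $B_sh$. Let $m_1,m_2,m_3$ be pairwise coprime, and so large that no $\Gamma_{m_i}$ has a nontrivial element of length at most $\max\{t,6(s+r)\}$.

Greedy coloring of $G_{m_i}$ gives a $t$-proper labeling $c_i\colon\Gamma\to\{1,\dots,N\}$ of period $m_i$. Choose weights $\omega_i\colon G_{m_i}\to(0,\infty)$ generically, so that for $i\neq j$ the map $(a,a')\mapsto\omega_i(a)/\omega_j(a')$ is injective on $G_{m_i}\times G_{m_j}$. We regard the $\omega_i$ as functions on $\Gamma$. For $\lambda\in\Delta$ define
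$$z_\lambda(h)=(i,c_i(h)),\quad\mbox{where $i$ is the least index maximizing }\lambda_i\,\omega_i(h).$$
This labeling is $t$-proper, so $y_\lambda=\Phi(z_\lambda)$ is defined. If $\lambda\in\Delta_I$, then $z_\lambda$ has period $m_I$, and hence so does $y_\lambda$.

Let $T_\lambda$ be the set of $h$ at which the maximum is attained more than once. A tie between $i$ and $j$ determines the ratio $\omega_i(h)/\omega_j(h)$, and hence the coset of $h$ modulo $\Gamma_{m_im_j}$. So $T_\lambda$ is covered by three cosets, in each of which distinct points are more than $6(s+r)$ apart. Consequently a subset of $T_\lambda$ that is connected by steps of size at most $2(s+r)$ has at most three points, and all clusters of $B_sT_\lambda$ are finite.

The $\omega_i$ take finitely many values, so $\lambda$ has a neighborhood $U_\lambda$ such that $z_{\lambda'}=z_\lambda$ off $T_\lambda$ for all $\lambda'\in U_\lambda$. Then
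$$D(\{y_{\lambda'}\colon\lambda'\in U_\lambda\})\subseteq B_sT_\lambda,$$
so these points form a simplex of $\sK(Y)$. Triangulate $\Delta$ so finely that each simplex lies in some $U_\lambda$, and send each vertex $\lambda'$ to $y_{\lambda'}$. The result is a periodic triangle of type $(m_1,m_2,m_3)$, and (3) holds.
\end{proof}

We next separate the arithmetic part of the criterion from the fundamental group.

\begin{cor}\label{cor:primes}
If $Y$ is continuously solvable, then for every prime $\ell$ there is $m$ prime to $\ell$ such that some connected component of $\sK_m(Y)$ is invariant under the shift. If $\sK(Y)$ is simply connected, then the converse holds.
\end{cor}

\begin{proof}
Take a periodic triangle with $m_1,m_2$ prime to $\ell$. The image of $G_{m_1}*G_{m_2}$ under \eqref{eq:J} is a connected invariant subcomplex of $\sK_{m_1m_2}(Y)$. This proves the first statement.

For the converse, choose an invariant component of some $\sK_{m_0}(Y)$. For each prime $\ell$ dividing $m_0$, choose another one, of period prime to $\ell$. Join these finitely many complexes by paths, and add all translates of the paths, to get a finite connected invariant subcomplex $K$. Choose $M$ so that $K\subseteq\sK_M(Y)$ and finitely many loops generating $\pi_1(K)$ are null-homotopic in $\sK_M(Y)$. Attach a free $G_M$-orbit of disks to $K$ along the translates of each of these loops. The resulting space $Z$ is simply connected and maps equivariantly to $\sK_M(Y)$.

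For every prime $\ell$, the complex $K$ contains a connected invariant subcomplex of some period $m$ prime to $\ell$. The Sylow $\ell$-subgroup of $G_M$ consists of $m$-th powers, so it fixes this subcomplex pointwise. Thus $Z$ is admissible, and Theorem~\ref{thm:real} and Lemma~\ref{lem:glue} apply.
\end{proof}

Let $S\subseteq\Gamma\setminus\{1\}$ be finite and symmetric. Let $\chi_c$ be the continuous chromatic number of the Schreier graph of $S$ on $F(2^\Gamma)$. Let $\chi_m$ be the chromatic number of the Cayley graph of $S$ on $G_m$, taken to be $\infty$ if that graph has loops.

\begin{cor}\label{cor:chrom}
If $\chi_\infty=\limsup_m\chi_m$, then $\chi_\infty\leq\chi_c\leq3\chi_\infty-2$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}(3), there are proper $\chi_c$-colorings of every large period. This gives the lower bound.

For the upper bound, choose pairwise coprime $m_i$ with $\chi_{m_i}\leq\chi_\infty$, and apply Theorem~\ref{thm:patch} with $S\subseteq B_R$. Composing $\theta_i$ with a coloring of $G_{m_i}$, we get proper colorings $c_i$ of $B_R\cdot X_i$. Following an idea of Conley and Miller \cite{CM}, we let their palettes share the color $0$ and no other. Put
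$$W_i=X_i\cup\{x\in S\cdot X_i\colon c_i(x)\neq0\},$$
and give $x$ the color $c_i(x)$ for the least $i$ with $x\in W_i$. If $x$ receives $0$ from $c_i$, then $x\in X_i$, so all its neighbors lie in $W_i$ and are colored by some $c_j$ with $j\leq i$. Hence two neighbors of the same color would be colored by the same $c_i$, which is impossible.
\end{proof}

\section{Clopen Tilings of $\fzn$ by Boxes}\label{sec:boxes}

A {\em box} is a set $T=\Z^n\cap\prod_j[0,t_j)$, with sides $t_j\geq1$. We put $\Lambda_T=\prod_jt_j\Z$. A {\em clopen tiling} of a free $\Z^n$-space by $\sT$ is a partition into sets $T\cdot x$, $T\in\sT$, such that for each $T$ the set of corners $x$ used is clopen. Tilings by $\sT$ form a subshift of finite type. In this section $|g|$ is the $\ell_\infty$-norm.

Assume that $\sT$ satisfies $(*)$. Let $M$ be a common multiple of all sides, let $G=(\Z/M\Z)^n$, and let $H_T$ be the image of $\Lambda_T$ in $G$. Let $K$ be the complex whose vertices are the cosets of the lattices $\Lambda_T$, and whose simplices are the sets of cosets with a common point. The group $G$ acts on $K$ by translation.

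\begin{lem}\label{lem:coset}
$K$ is admissible.
\end{lem}

\begin{proof}
The complex $K$ is the nerve of the covering of $G$ by the cosets of the subgroups $H_T$. By \cite[Theorem 2.4]{AH}, such a nerve is connected if the subgroups generate $G$. It is simply connected if the natural map $\widetilde G\to G$ is an isomorphism, where $\widetilde G$ is the free product of the subgroups amalgamated along their pairwise intersections.

The Sylow $\ell$-subgroup $P_\ell$ of $G$ is the sum of its coordinate subgroups $P_{\ell,j}$, and $P_{\ell,j}\leq H_T$ whenever $\ell\nmid t_j$. So $(*)$ says that any $P_\ell$ and $P_{\ell',j}$ lie in a common $H_T$. In particular some $H_T$ contains $P_\ell$, which gives a homomorphism $\iota_\ell\colon P_\ell\to\widetilde G$. For every $T'$, it agrees on $P_\ell\cap H_{T'}$ with the natural map of $H_{T'}$. Hence the images of the $\iota_\ell$ generate $\widetilde G$, and by $(*)$ they commute with one another. They therefore combine to a surjective section of $\widetilde G\to G$, and $K$ is simply connected.

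The cosets of those $H_T$ that contain $P_\ell$ span an invariant subcomplex fixed pointwise by $P_\ell$. By $(*)$ these subgroups generate $G$, so this subcomplex is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Assume $(*)$, let $X=\fzn$, and put $N=|\sT|$. By Lemma~\ref{lem:coset} and Theorem~\ref{thm:real}, there is $\varphi$ as in Definition~\ref{def:real} with $R=2MN$. Let $d_T(x)$ be the distance from $x$ to the set where $\varphi$ is a coset of $\Lambda_T$. List the numbers $d_T(x)$ in increasing order, beginning with $0$, and stop at the first gap larger than $2M$, if there is one. Let $I(x)\subseteq\sT$ be the set of boxes listed. Then $I$ is continuous, and
$$d_T(x)\leq2M(N-1),\quad d_{T'}(x)>d_T(x)+2M\qquad\mbox{for }T\in I(x),\ T'\notin I(x).$$
If $\rho(x,x')\leq2M$, then one of $I(x)$, $I(x')$ contains the other. Otherwise, for $T\in I(x)\setminus I(x')$ and $T'\in I(x')\setminus I(x)$, we would have
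$$d_{T'}(x)>d_T(x)+2M\geq d_T(x')>d_{T'}(x')+2M\geq d_{T'}(x).$$

For $T\in I(x)$, the simplex $\sigma_x$ contains exactly one coset $\theta_T(x)$ of $\Lambda_T$. These cosets have a common point. Their intersection is $a+\Lambda_Q$, where the sides of the box $Q$ are the least common multiples of the corresponding sides in $I(x)$, and where we take $a\in Q$. Let $Q(x)=(Q-a)\cdot x$. This set contains $x$ and has diameter less than $M$.

Suppose that $Q(x)$ meets $Q(x')$. Then $x'=g\cdot x$ with $|g|<2M$, and we may assume $I(x)\subseteq I(x')$. As in the proof of Theorem~\ref{thm:patch}, $\theta_T(x')=\theta_T(x)+g$ for $T\in I(x)$. Hence $Q(x')$ is a union of cells of the grid $\{(Q-a+v)\cdot x\colon v\in\Lambda_Q\}$, and so $Q(x)\subseteq Q(x')$. It follows that the maximal sets among the $Q(x)$ form a clopen partition of $X$ into boxes. Each of them can be cut into a grid of copies of some $T\in\sT$, and we use the first such $T$ in a fixed order. This is the required tiling.

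Now let $n\geq2$, and let $\sT$ be a set of cubes for which $(*)$ fails. Then there are primes $\ell,\ell'$ such that the side of each cube is divisible by one of them. By Theorem~\ref{thm:univ}, a clopen tiling of $\fzn$ gives one of $F(2^{\Z^2})\times F(2^{\Z^{n-2}})$, the second factor being omitted if $n=2$. Fixing the second coordinate and subdividing the squares, we obtain a clopen tiling of $F(2^{\Z^2})$ by $\ell\times1$ and $1\times\ell'$ boxes. Chandgotia and Thorat \cite{CT} proved that no such tiling exists for any integers $\ell,\ell'>1$.
\end{proof}

By Theorem~\ref{thm:main}(3), a set of boxes satisfying $(*)$ tiles every sufficiently large torus $(\Z/m\Z)^n$. For comparison, consider $k\leq n$ cubes whose sides are divisible by primes $\ell_1,\dots,\ell_k$ respectively. As in de Bruijn's argument \cite{dB}, the function $\prod_{j\leq k}e^{2\pi ix_j/\ell_j}$ sums to zero over every tile, but not over a cube whose side is prime to all the $\ell_j$. So these cubes do not tile all large boxes.

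\section{Continuous Graph Homomorphisms}\label{sec:hom}

Here $\Gamma=\Z^n$ with its standard generators $\pm e_i$. Attach a disk to $H$ along each closed walk of length $4$, and let $\tH$ be the $1$-skeleton of the universal cover. It is a bipartite graph on which $\pi_1^*(H)$ acts by deck transformations. An element $\gamma$ is odd exactly when it exchanges the two sides, and $\tau(\gamma)=\lim_kd(v,\gamma^kv)/k$ for every vertex $v$.

A {\em flip} changes one interior vertex of a walk, and a {\em backtrack} is a subwalk $(u,v,u)$. Any two walks in $\tH$ with the same endpoints are related by flips and by insertions and deletions of backtracks.

\subsection{Proof of Theorem~\ref{thm:hom}(2)}
This is a covering space argument, in the spirit of the cocycles of \cite{Sc}. Suppose that there is a continuous homomorphism for some $n\geq2$. Passing to a slice as in the last section, we may assume $n=2$. Let $Y$ be the space of homomorphisms $\Z^2\to H$, with range $1$. Take a periodic triangle with $m_1$ odd, and write the simplicial map \eqref{eq:J} as $v\mapsto y_v$.

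Every $y\in Y$ lifts to a homomorphism $\tilde y\colon\Z^2\to\tH$, uniquely up to $\pi_1^*(H)$. For a simplex $\sigma$ of $\sK(Y)$, the components of $D(\sigma)$ are bounded even when diagonal steps are allowed. By planar duality, $\Z^2\setminus D(\sigma)$ has exactly one infinite component $O(\sigma)$. Lifts of elements of $\sigma$ that agree at one point of $O(\sigma)$ agree on all of it, and $O(\sigma)\subseteq O(\sigma')$ for $\sigma'\subseteq\sigma$.

Call a choice of lifts $(\tilde y_v)$ {\em coherent} if $\tilde y_v$ and $\tilde y_{v'}$ agree on $O(\{y_v,y_{v'}\})$ for all adjacent $v,v'$. By the last paragraph, transporting a lift around a triangle of $J$ returns the same lift. As $J$ is simply connected, a coherent choice exists and is unique up to $\pi_1^*(H)$. The shift of a coherent choice is coherent, so there is $\gamma$ with
$$e_1\cdot\tilde y_v=\gamma\,\tilde y_{e_1\cdot v}\quad\mbox{for all }v.$$
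For $v\in G_{m_1}$ and any positive multiple $N$ of $m_1$, this gives $\tilde y_v(Ne_1)=\gamma^N\tilde y_v(0)$. So a walk of length $N$ joins $\tilde y_v(0)$ to its image under $\gamma^N$. Taking $N=m_1$ shows that $\gamma$ is odd, and letting $N\to\infty$ shows that $\tau(\gamma)\leq1$.

\subsection{Proof of Theorem~\ref{thm:hom}(1)}
For real $\eta$ and an integer $u$, let $\langle\eta\rangle_u$ be the integer in $(\eta-1,\eta+1]$ with the parity of $u$. If $u-u'$ is odd, then
\begin{equation}\label{eq:round}
\langle\eta\rangle_u-\langle\eta'\rangle_{u'}\mbox{ is odd, and has absolute value less than }|\eta-\eta'|+2.
\end{equation}
In particular it equals $\pm1$ when $|\eta-\eta'|\leq1$. We first deform a walk invariant under $\gamma$ into one that can be traversed quickly.

\begin{lem}\label{lem:walks}
Let $\gamma$ be odd with $\tau(\gamma)<1$. There are positive integers $k,q,a$, with $a$ odd, and walks $w_0,\dots,w_q\colon\Z\to\tH$ such that:
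\begin{enumerate}
\item[(i)] $w_j(u+ka)=\gamma^kw_j(u)$ for all $j$, and $w_0(u+a)=\gamma w_0(u)$;
\item[(ii)] $w_j(u)$ is adjacent to $w_{j'}(u')$ if $|j-j'|\leq1$ and $|u-u'|=1$;
\item[(iii)] $w_q(u)$ is adjacent to $w_q(u')$ if $u-u'$ is odd and $|u-u'|\leq a+3$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a vertex $o$. For large $k$ there is a walk $\beta$ from $o$ to $\gamma^ko$ whose length $b$ satisfies $1\leq b<k$. Note that $b\equiv k\pmod2$. Fix a walk $\alpha$ from $o$ to $\gamma o$. The concatenation of $\alpha,\gamma\alpha,\dots,\gamma^{k-1}\alpha$ can be changed into $\beta$ by flips and by inserting and deleting backtracks. Choose an odd $a\geq3k$ that exceeds the lengths of all walks in this process.

Pad $\alpha$ with backtracks to length $a$, and extend it by $w_0(u+a)=\gamma w_0(u)$. Extend $\beta$ by $\beta(u+b)=\gamma^k\beta(u)$, put $c=b/(ka)$, and let $w(u)=\beta(\langle cu\rangle_u)$. Then $w(u+ka)=\gamma^kw(u)$. Since $c(a+3)\leq1$, it follows from \eqref{eq:round} that $w$ is a walk with the property in (iii).

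Deleting backtracks turns the restrictions of $w_0$ and $w$ to $[0,ka]$ into the concatenation above and $\beta$, respectively. So these restrictions are related through walks of length at most $ka$. Pad all the intermediate walks to length $ka$ with backtracks at the end. Consecutive padded walks are then related by flips alone, because the flip $(u,v,u,v')\to(u,v',u,v')$ moves a backtrack one step along a walk.

We get a sequence of walks on $[0,ka]$ from $w_0$ to $w_q=w$, in which consecutive terms differ in at most one interior position; we may take $q\geq1$. Extend them to $\Z$ by the first rule in (i). Then $w_j$ and $w_{j+1}$ never differ at two consecutive integers, which gives (ii).
\end{proof}

Let $X=\fzn$, and let $\hgt(g)$ be the sum of the coordinates of $g\in\Z^n$. Relative to a base point $x$, the edge from $g\cdot x$ to $(g+e_i)\cdot x$ has {\em level} $\hgt(g)$. Given $p\colon X\to\Z/k\Z$, call the edge from $x$ to $e_i\cdot x$ {\em broken} if $p(e_i\cdot x)\neq p(x)+1$.

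\begin{lem}\label{lem:phase}
For all $k$ and $R$ there is a continuous $p\colon X\to\Z/k\Z$ such that the broken edges in any ball of radius $R$ lie on at most $39$ levels.
\end{lem}

\begin{proof}
Choose distinct primes $m_1,m_2,m_3>2R$, and put $\delta_{ij}=1/m_i-1/m_j$. Choose an integer $L$ with $(2R+2)/L<|\delta_{ij}|$ for all $i\neq j$, and apply Theorem~\ref{thm:patch} with radius $2L$. On $B_{2L}\cdot X_i$, let $\eta_i(x)\in\{0,\dots,m_i-1\}$ be the sum of the coordinates of $\theta_i(x)$ modulo $m_i$, and let
$$s_i(x)=\rho(x,X_i)/L+\eta_i(x)/m_i.$$
Let $i(x)$ be the least index minimizing $s_i(x)$ among those defined, and let $p(x)=\eta_{i(x)}(x)\bmod k$. The minimum is less than $1$, so $\rho(x,X_{i(x)})<L$.

Fix a ball $W$ of radius $R$. For each index $i$ chosen somewhere in $W$, the function $\eta_i$ is defined on all of $W$. It increases by $1$ along the edges of $W$, except on at most one level, where it returns to $0$. Set aside these at most three levels.

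On any other level, a broken edge has different indices $i,j$ at its two ends. Then $s_i-s_j$ changes sign, in the weak sense, along the edge, so $|s_i-s_j|\leq|\delta_{ij}|+2/L$ at its lower end. The heights in $W$ split into at most three intervals, on each of which $s_i-s_j$ is within $2R/L$ of an affine function of the height with slope $\delta_{ij}$. At the level of the broken edge this affine function has absolute value less than $2|\delta_{ij}|$, which leaves at most four levels in each interval. There are three pairs of indices, so the total is at most $3+3\cdot3\cdot4=39$.
\end{proof}

Now take $k,q,a$ and the $w_j$ from Lemma~\ref{lem:walks}. Put $R=78a(2q+1)$, and take $p$ from Lemma~\ref{lem:phase} for the radius $R+q$. Let $j(x)$ be the minimum of $q$ and the distance from $x$ to the endpoints of the broken edges. Call an edge {\em fast} if $j=q$ at both ends, and {\em slow} otherwise. Give slow edges weight $1/a$ and fast edges weight $1+1/a$. For a path $\omega$ in the Schreier graph, let $|\omega|$ be its length, $\wt(\omega)$ its total weight, and $\hgt(\omega)$ its net gain in height.

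The level of a slow edge is within $q$ of the level of a nearby broken edge. So the slow edges of a path $\omega$ of length $R$ lie on at most $39(2q+1)=R/(2a)$ levels, and $\omega$ has at least $\hgt(\omega)-R/(2a)$ fast edges. Cutting an arbitrary path into pieces of length $R$ and a remainder, we get
$$\wt(\omega)-\hgt(\omega)\geq|\omega|/(2a)-R.$$
Let $\xi(x)$ be the minimum of $\wt(\omega)-\hgt(\omega)$ over all paths ending at $x$. The trivial path gives $0$, so only paths of length at most $2aR$ matter. Hence $\xi$ is continuous and takes finitely many values. Extending paths by one edge shows that for $x'=e_i\cdot x$,
\begin{equation}\label{eq:xi}
a\,|1+\xi(x')-\xi(x)|\leq\begin{cases}1,&\mbox{if the edge is slow,}\\ a+1,&\mbox{if it is fast.}\end{cases}
\end{equation}

For an integer $\bar p$ representing $p(x)$, define
$$F(x)=\gamma^{-\bar p}\,w_{j(x)}\big(\langle a(\bar p+\xi(x))\rangle_{\bar p}\big)\in\tH.$$
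By Lemma~\ref{lem:walks}(i) and since $a$ is odd, this does not depend on the representative. If $j(x)=0$, it does not depend on the integer $\bar p$ at all. The map $F$ is continuous.

Let $x'=e_i\cdot x$. Either the edge is not broken, or $j(x)=j(x')=0$. In both cases we may compute $F(x)$ with some $\bar p$ and $F(x')$ with $\bar p+1$. Thus
$$F(x)=\gamma^{-\bar p}w_{j(x)}(u),\qquad\gamma F(x')=\gamma^{-\bar p}w_{j(x')}(u'),$$
where $u-u'$ is odd. By \eqref{eq:round} and \eqref{eq:xi}, $|u-u'|=1$ if the edge is slow, and $|u-u'|\leq a+3$ if it is fast. By Lemma~\ref{lem:walks}(ii) and (iii), the vertices $F(x)$ and $\gamma F(x')$ are adjacent. So the projection of $F$ to $H$ is a continuous homomorphism, which proves Theorem~\ref{thm:hom}.

\section{Further Remarks on Coprime Periods}\label{sec:more}

Two periods do not suffice when $n\geq2$. Let $Y$ be the space of tilings of $\Z^n$ by cubes of sides $2$ and $3$. The two standard grid tilings have periods $2^j$ and $3^j$ for every $j\geq1$. For large $j$ they are joined by a path in $\sK_{6^j}(Y)$: retile the cubes of the grid of side $6$, one periodic family at a time. Yet $Y$ is not continuously solvable, by Theorem~\ref{thm:boxes}. So the triangle in Theorem~\ref{thm:main} cannot be replaced by an edge. Likewise, two patches in Theorem~\ref{thm:patch} would give a clopen tiling by two cubes, by the construction in Section~\ref{sec:boxes}.

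Theorems~\ref{thm:main} and \ref{thm:patch} use Theorem~\ref{thm:top} only for the join $J$. In that case there is a second, explicit proof, modeled on the self-map of Conner and Floyd \cite{CF}. Let $N_i\in\Z G$ be the sum of the elements of $G_{m_i}$. For $\{i,j,k\}=\{1,2,3\}$, choose integers with $a|G_{m_j}|+b|G_{m_k}|=1$, and put $u_i=aN_j+bN_k$. The central element
$$u=1-(1-u_1)(1-u_2)(1-u_3)$$
maps to $1$ in each $\Z G_{m_i}$. So multiplication by $u$ is a chain map of $C_*(J)$ that fixes every vertex.

This chain map is induced by an equivariant map $f\colon J\to J$. Indeed, send one edge $e$ of each connected graph $G_{m_i}*G_{m_j}$ to a path in that graph with chain $ue$, and extend equivariantly. Then fill in the single free orbit of triangles, using $\pi_1(J)=1$ and $\pi_2(J)=H_2(J)$. The group $H_2(J)$ is the tensor product of the three augmentation ideals, so every $N_i$ annihilates it, and hence so does $u$. As $J$ has the homotopy type of a wedge of $2$-spheres, $f$ is null-homotopic. Therefore any equivariant map to $J$ from a skeleton of a free complex extends over the next skeleton after composition with $f$, and the result follows by induction.

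Two parts of the applications remain open here. Condition $(*)$ is not necessary for general boxes: the boxes $2\times1$, $1\times2$ and $3\times3$ violate it, but tile $F(2^{\Z^2})$ continuously by the criterion of \cite{CT}.

\begin{ques}
For $n\geq3$, which finite sets of boxes admit a periodic triangle of pairwise coprime type?
\end{ques}

\begin{ques}
Suppose that the least value of $\tau$ on the odd elements of $\pi_1^*(H)$ is $1$. What determines the set of dimensions $n$ for which $\fzn$ has a continuous homomorphism to $H$?
\end{ques}

\end{document}
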